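\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb C}

\begin{document}

\title{Complete pluripolarity is a local property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be a subset of a Stein space $X$ which, near each point of $X$, is the $-\infty$ locus of a plurisubharmonic (psh) function. We prove that $E$ is the $-\infty$ locus of a global psh function, whose growth can be controlled by any continuous psh exhaustion. This removes the hypothesis that $E$ is closed from a theorem of Col\c toiu. The analogous statement for $\omega$-psh functions holds on every compact Hermitian manifold.

We deduce a characterization of complete pluripolar sets, and we show that the one expected in terms of pluripolar hulls is false: a $G_\delta$ subset of $\C^2$ can be equal to its pluripolar hull without being complete pluripolar.
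\end{abstract}

\maketitle

\section*{Introduction}

Let $E$ be a subset of a complex space $X$. It is called {\em complete pluripolar} in $X$ if it has empty interior and is the {\em polar set} $\{\psi=-\infty\}$ of a plurisubharmonic (psh) function $\psi$ on $X$. It is {\em locally complete pluripolar} if every point of $X$ has a neighborhood $U$ in which $E\cap U$ is complete pluripolar. Do these two notions agree when $X$ is Stein? For $X=\C^n$, Josefson's theorem \cite{Jo78} shows that a locally complete pluripolar set is contained in a complete pluripolar one, which may however be larger. Col\c toiu \cite{Col90} proved that the answer is positive when $E$ is {\em closed}. In general a polar set is only a $G_\delta$, and it can be dense. For such sets the answer is positive in $\C$ by a theorem of Deny \cite{De47}, but as far as we know the question has remained open in higher dimension, even in $\C^2$.

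\smallskip

We answer it here for arbitrary sets. The defining function can be chosen with the growth that Coman, Guedj and Zeriahi obtained for extensions from subvarieties \cite[Theorem A]{CGZ}, and with arbitrarily mild singularities:

\medskip

\noindent{\bf Theorem A.}
{\em Every locally complete pluripolar subset $E$ of a Stein space $X$ is complete pluripolar. More precisely, let $u$ be a continuous psh exhaustion function on $X$, let $c>1$, and let $g<u$ be an upper semicontinuous function on $X$ which equals $-\infty$ on $E$. Then there is a psh function $\psi$ on $X$ such that
$$\{\psi=-\infty\}=E\qquad\text{and}\qquad g\leq\psi<c\max\{u,0\}\ \text{ on }X.$$}

One may take $g\equiv-\infty$. After rescaling, the locally complete pluripolar subsets of $\C^n$ are therefore exactly the polar sets of functions in the Lelong class. For sets already known to be complete pluripolar in $\C^n$, this is due to Bedford and Taylor \cite{BT88}.

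The proof of the growth bound adapts the induction over ``annuli'' of \cite[Proposition 1.3]{CGZ}. Each step of that induction produces a function which is well controlled on one compact set and equals a prescribed barrier outside a larger one, and the compact sets grow so fast that the losses are summable. Before controlling the growth, we run a similar induction towards $E$, along compact sets which fill out $X\setminus E$. The barriers are the same in all charts, so we obtain local defining functions with bounded differences. These can be patched as in \cite{CM85,Col90}. The difficulty is that when $E$ is not closed a defining function need not be bounded on the compact subsets of $X\setminus E$. The main new ingredient, Proposition \ref{P:key}, makes it bounded on any one of them without changing its polar set.

\medskip

The same construction applies on compact manifolds, with quasiplurisubharmonic (qpsh) functions in place of psh ones (see section \ref{S:qpsh} for the notation).

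\medskip

\noindent{\bf Theorem B.}
{\em Let $V$ be a compact complex manifold with a Hermitian form $\omega$, and let $E\subset V$ be locally complete pluripolar. Then $E=\{\varphi=-\infty\}$ for some $\varphi\in PSH(V,\omega)$. If $g<0$ is upper semicontinuous on $V$ and equals $-\infty$ on $E$, one can also require that $g\leq\varphi\leq0$.}

\medskip

The inclusion $E\subset\{\varphi=-\infty\}$ was known, for all locally pluripolar sets, by work of Guedj and Zeriahi \cite{GZ05} in the K\"ahler case and of Vu \cite{Vu19} in general.

\smallskip

Deny's theorem states that every polar $G_\delta$ subset of $\C$ is the $-\infty$ locus of a subharmonic function on $\C$. The lower bound in Theorem A gives a substitute for it in several variables:

\medskip

\noindent{\bf Corollary C.}
{\em Let $E$ be a $G_\delta$ set with empty interior in a Stein space $X$. The following are equivalent:

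(i) $E$ is complete pluripolar in $X$.

(ii) $E$ is a countable union of locally complete pluripolar subsets of $X$.

(iii) For every compact set $K\subset X\setminus E$ there is a psh function on $X$ which equals $-\infty$ on $E$ and is bounded on $K$.}

\medskip

Recall that the {\em pluripolar hull} $E^*$ of $E$ in $X$ is the intersection of the polar sets of all psh functions on $X$ which equal $-\infty$ on $E$. Thus $E^*=E$ means that (iii) holds whenever $K$ is a point. Zeriahi \cite{Ze89} proved that in a pseudoconvex domain a pluripolar $G_\delta$ set with $E^*=E$ is complete pluripolar, provided that it is also an $F_\sigma$. Whether this last hypothesis can be dropped is a long-standing question (see e.g. \cite{LP99}). We show that it cannot, so the compact sets in (iii) cannot be replaced by points.

\medskip

\noindent{\bf Theorem D.}
{\em There is a bounded pluripolar $G_\delta$ set $E\subset\C^2$ which satisfies $E^*=E$ and is not complete pluripolar in $\C^2$.}

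\medskip

Section \ref{S:pfTA} contains the proof of Theorem A, and section \ref{S:qpsh} that of Theorem B. Corollary C and Theorem D are proved in section \ref{S:hull}. There we also show by examples that the condition $E^*=E$ is not local, and that bounded differences cannot be obtained by reparametrizing given defining functions.

\section{Proof of Theorem A}\label{S:pfTA}

Complex spaces are assumed to be reduced and second countable. A function on such a space is psh (resp. smooth, resp. smooth and strictly psh) if, in local embeddings into some $\C^N$, it is locally the restriction of a function with that property. It is convenient to count the constant $-\infty$ as psh. By \cite[Theorem 5.3.1]{FN80}, an upper semicontinuous (usc) function with values in $[-\infty,+\infty)$ is psh if and only if its composition with every holomorphic disc is subharmonic or identically $-\infty$. Hence, as on manifolds, decreasing limits of psh functions are psh, and so is the supremum of a family of nonpositive psh functions when it is usc. In particular, a series of psh functions has a psh sum if on each compact set all but finitely many terms are nonpositive.

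\smallskip

We begin with the result on which each step of the induction rests. The idea is to regularize $\varphi$ by an amount which depends on a point $x\in K$, and then to take the supremum over $x$. It was suggested by the classical argument, going back to Le Cam, for the uniform tightness of convergent sequences of measures.

\begin{Proposition}\label{P:key}
Let $U$ be a complex space, and let $\varphi$ be the limit of a decreasing sequence of continuous psh functions $\varphi_n:U\to(-\infty,0]$, $n\geq1$. If $K\subset\{\varphi>-\infty\}$ is compact, there is a psh function $\widetilde\varphi\leq0$ on $U$ such that
$$\{\widetilde\varphi=-\infty\}=\{\varphi=-\infty\}\qquad\text{and}\qquad\widetilde\varphi\geq-2\ \text{ on }K.$$
\end{Proposition}

\begin{proof}
We may assume that $K\neq\emptyset$. Set $\varphi_0=0$ and $\varphi_\infty=\varphi$. For $x\in K$ and $k\geq1$ let
$$n_k(x)=\sup\{n\in\mathbb N:\,\varphi_n(x)>-k\}\in\{0,1,2,\dots,\infty\}.$$
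Then
\begin{equation}\label{e:nk}
\varphi_{n_k(x)}(x)\geq-k,\qquad\text{and}\qquad n_k(x)=\infty\ \text{ if }\varphi(x)>-k.
\end{equation}
Define
$$\Phi(x,z)=\sum_{k\geq1}2^{-k}\varphi_{n_k(x)}(z),\qquad\widetilde\varphi(z)=\sup_{x\in K}\Phi(x,z),\qquad z\in U.$$
Each function $\Phi(x,\cdot)$ is psh and lies between $\varphi$ and $0$.

We claim that $\Phi$ is usc on $K\times U$. Fix $k$ and a point $(x_0,z_0)$, and let $n\leq n_k(x_0)$ be finite. Since the sequence $\{\varphi_n\}$ decreases, $\varphi_n(x_0)>-k$. By continuity $n_k(x)\geq n$ for $x\in K$ near $x_0$, so
$$\limsup_{(x,z)\to(x_0,z_0)}\varphi_{n_k(x)}(z)\leq\varphi_n(z_0).$$
Taking $n=n_k(x_0)$ if this number is finite, and letting $n\to\infty$ otherwise, we see that $(x,z)\mapsto\varphi_{n_k(x)}(z)$ is usc. A series of nonpositive usc functions has a usc sum, which proves the claim.

As $K$ is compact, it follows that $\widetilde\varphi$ is usc, hence psh. For $x\in K$ we have by \eqref{e:nk}
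$$\widetilde\varphi(x)\geq\Phi(x,x)\geq-\sum_{k\geq1}k2^{-k}=-2.$$
If $\varphi(z)>-\infty$ then $\widetilde\varphi(z)\geq\varphi(z)>-\infty$. Suppose that $\varphi(z)=-\infty$. Since $\varphi$ is finite on $K$, \eqref{e:nk} gives for every $x\in K$ an index $k$ with $n_k(x)=\infty$. Thus $\Phi(x,z)=-\infty$ for every $x\in K$, and $\widetilde\varphi(z)=-\infty$.
\end{proof}

Now let $E$ be a locally complete pluripolar subset of a complex space $X$, which for the moment need not be Stein. Near any point of $X$ we can extend a defining function of $E$ to a ball in some $\C^N$, shrink the ball, subtract a constant and regularize by convolution. Hence there are open sets
$$W_i\Subset V_i\Subset U_i,\qquad i\in I,$$
where $I$ is countable, $\{U_i\}$ is locally finite and $\bigcup W_i=X$, and there are functions $\phi_i$ on $U_i$ which satisfy the hypothesis of Proposition \ref{P:key} and have polar set $E\cap U_i$.

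We call a sequence $\{A_j\}_{j\geq1}$ of compact sets {\em admissible} if it is increasing and its union is $X\setminus E$. Such sequences exist, because $X\setminus E$ is the union of the countably many compact sets $\overline V_i\cap\{\phi_i\geq-m\}$. A given compact subset of $X\setminus E$ need not lie in any $A_j$. However, $\{A_j\cup A_j'\}$ is again admissible for every increasing sequence of compact sets $A'_j\subset X\setminus E$.

\begin{Proposition}\label{P:diff}
Let $\{A_j\}$ be admissible. There are psh functions $v_i\leq0$ on $V_i$, with polar set $E\cap V_i$, such that for all $i,l\in I$ and $j\geq1$,
$$v_i\geq-j\ \text{ on }A_j\cap V_i,\qquad v_i\leq v_l+2\ \text{ on }V_i\cap V_l.$$
\end{Proposition}

\begin{proof}
We construct inductively an admissible sequence $\{K_j\}$ with $K_j\supset A_j$, and psh functions $h_{i,j}:U_i\to[-1,0]$, such that for all $i\in I$ and $j\geq1$,
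\begin{equation}\label{e:h}
h_{i,j}\geq-2^{-j}\ \text{ on }V_i\cap K_j,\qquad h_{i,j}=-1\ \text{ on }V_i\setminus K_{j+1}.
\end{equation}

Let $K_1=A_1$, and suppose that the compact set $K_j\subset X\setminus E$ has been chosen. The set $I_j$ of indices $i$ for which $\overline V_i$ meets $K_j$ is finite. For $i\notin I_j$ put $h_{i,j}\equiv-1$. For $i\in I_j$, Proposition \ref{P:key} provides a psh function $\phi_{i,j}\leq0$ on $U_i$, with polar set $E\cap U_i$, such that $\phi_{i,j}\geq-2$ on $\overline V_i\cap K_j$. Put
$$h_{i,j}=\max\{2^{-j-1}\phi_{i,j},-1\},\qquad L_{i,j}=\overline V_i\cap\{\phi_{i,j}\geq-2^{j+1}\}.$$
The sets $L_{i,j}$ are compact and disjoint from $E$. So the same is true of
$$K_{j+1}=K_j\cup A_{j+1}\cup\bigcup_{i\in I_j}L_{i,j},$$
and \eqref{e:h} holds.

The function $v_i=\sum_{j\geq1}h_{i,j}$ is psh and nonpositive on $V_i$. On $E\cap V_i$ all its terms equal $-1$, so $v_i=-\infty$ there. For $z\in X\setminus E$ let $N=N(z)$ be the least index with $z\in K_N$. If $z\in V_i$, then \eqref{e:h} shows that $h_{i,j}(z)=-1$ for $j\leq N-2$ and that $h_{i,j}(z)\geq-2^{-j}$ for $j\geq N$. Therefore
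$$-N(z)\leq v_i(z)\leq-N(z)+2,\qquad z\in V_i\setminus E.$$
Since $N(z)$ does not depend on $i$, and $N\leq j$ on $A_j$, the proposition follows.
\end{proof}

We patch these functions by the standard method for psh functions with bounded differences (see \cite{CM85,Col90}, and the discussion in \cite[section 6]{Col09}). Fix smooth functions $\theta_i:X\to[0,2]$ with compact support in $V_i$, such that $\theta_i=2$ on $W_i$.

\begin{Lemma}\label{L:patch}
With $\{A_j\}$ and $v_i$ as in Proposition \ref{P:diff}, let
$$v(z)=\max\{v_i(z)+\theta_i(z):\,i\in I(z)\},\qquad I(z)=\{i\in I:\,z\in V_i\}.$$
Then $\{v=-\infty\}=E$, $v\leq2$ on $X$, and $v\geq-j$ on $A_j$. Moreover, every $z_0\in X$ has a neighborhood on which $v=\max\{v_i+\theta_i:\,i\in I(z_0)\}$.
\end{Lemma}

\begin{proof}
Only the last assertion needs a proof. Choose $l$ with $z_0\in W_l$. By local finiteness, $z_0$ has a neighborhood $O\subset W_l$ which lies in $V_i$ for $i\in I(z_0)$ and misses the support of $\theta_i$ for $i\notin I(z_0)$. If $i\notin I(z_0)$, then on $O\cap V_i$ we have
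$$v_i+\theta_i=v_i\leq v_l+2=v_l+\theta_l.$$
As $l\in I(z_0)$, such indices $i$ can be omitted from the maximum on $O$.
\end{proof}

This already gives the first assertion of Theorem A.

\begin{Proposition}\label{P:Stein}
Let $E$ be a locally complete pluripolar subset of a Stein space $X$, and let $K\subset X\setminus E$ be compact. There is a psh function $w$ on $X$ which has polar set $E$ and is bounded on $K$.
\end{Proposition}

\begin{proof}
Take an admissible sequence with $K\subset A_1$, and let $v$ be the function of Lemma \ref{L:patch}. Being Stein, $X$ has a smooth strictly psh exhaustion function $\sigma>0$. For each integer $m\geq1$, only finitely many $\theta_i$ are not identically zero on the compact set $\{\sigma\leq m\}$. So there is $C_m>0$ such that $C_m\sigma+\theta_i$ is psh on $\{\sigma<m\}$ for all $i$.

Let $\chi$ be a convex function on $\mathbb R$ whose slope is at least $C_m$ on $[m-2,+\infty)$, for every $m\geq1$. Then
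$$\chi(\sigma)+\theta_i=\big(\chi(\sigma)-C_m\sigma\big)+(C_m\sigma+\theta_i)$$
is psh on each of the open sets $\{m-2<\sigma<m\}$, hence on $X$. By Lemma \ref{L:patch}, the function $w=v+\chi(\sigma)$ is locally a maximum of finitely many psh functions. Its polar set is $E$, and it is bounded on $K$ because $-1\leq v\leq2$ there.
\end{proof}

It remains to control the growth. As in \cite[Proposition 1.3]{CGZ}, we obtain $\psi$ as the limit of functions $\psi_j$ which decrease eventually on each compact set and coincide on $\{u\geq m_j\}$ with a barrier, here $\gamma_ju-j$. The levels $m_j$ increase so fast that the slopes $\gamma_j$ stay below $c$. Since a defining function of $E$ can be rescaled, we can write the limit as a series, in the manner of \cite{BT88}.

\medskip

\noindent{\em Proof of Theorem A.} Write $u^+=\max\{u,0\}$ and fix an admissible sequence $\{A_j\}$. For $j\geq1$ let
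$$m_j=\frac{2^j}{c-1},\qquad B_j=\{u\leq m_j\},\qquad\varepsilon_j=2^{-j}\min\Big\{1,\,\inf_{B_j}(u-g)\Big\}.$$
The function $u-g$ is positive and lower semicontinuous, and $B_j$ is compact, so $\varepsilon_j>0$. The set
$$F_j=B_j\cap\big(A_j\cup\{u-g\leq j+1\}\big)$$
is compact and disjoint from $E$. By Proposition \ref{P:Stein} there is a psh function $w_j$ on $X$ which has polar set $E$ and is bounded on $F_j$. Subtracting a constant and then multiplying by a small positive number, we arrange that
$$w_j<0\ \text{ on }B_j,\qquad w_j\geq-\varepsilon_j\ \text{ on }F_j.$$
Let $\rho_j=u^+/m_j-1$ and
$$h_j=\begin{cases}\max\{w_j,\rho_j\}&\text{on }\{u<m_j\},\\ \rho_j&\text{on }\{u\geq m_j\}.\end{cases}$$
On $\{u=m_j\}$ we have $w_j<0=\rho_j$. Hence $w_j<\rho_j$ near this set, and $h_j$ is psh on $X$. By construction,
\begin{gather}
h_j<0\ \text{ on }\{u<m_j\},\qquad h_j<u^+/m_j\ \text{ on }X,\qquad h_j=\rho_j\ \text{ on }E,\label{e:up}\\
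h_j\geq-1\ \text{ on }X,\qquad h_j\geq-\varepsilon_j\ \text{ on }F_j,\qquad h_j\geq0\ \text{ on }X\setminus B_j.\label{e:low}
\end{gather}

Put $\psi_j=u+h_1+\dots+h_j$. By \eqref{e:up} the limit $\psi=\lim\psi_j$ is psh on $X$. Since $\sum1/m_j=c-1$, we also get
$$\psi<u+(c-1)u^+\leq cu^+.$$
If $z\in E$ then $h_j(z)=\rho_j(z)\to-1$, so $\psi(z)=-\infty$. If $z\notin E$ then $z\in F_j$ for all large $j$, so $\psi(z)>-\infty$ by \eqref{e:low}.

Finally we check that $\psi(z)\geq g(z)$. We may assume that $t=u(z)-g(z)$ is finite. There are at most $\max\{t-1,0\}$ indices $j\geq1$ with $j+1<t$, and for each of them $h_j(z)\geq-1$. Let $j+1\geq t$. If $z\notin B_j$ then $h_j(z)\geq0$. If $z\in B_j$ then $z\in F_j$, so $h_j(z)\geq-\varepsilon_j\geq-2^{-j}\min\{1,t\}$. Altogether,
$$\psi(z)-u(z)\geq-\max\{t-1,0\}-\min\{1,t\}=-t,$$
which is the required inequality. \qed

\medskip

The constant $c$ cannot be taken equal to $1$, even with a non-strict upper bound. Let $X=\C$, $u=\log^+|z|$ and $E=\{2\}$. Let $g(z)=\log|z|-1/|z|$ for $|z|\geq3$, and $g=-\infty$ elsewhere. If $\psi$ is subharmonic and $g\leq\psi\leq u$, then $\psi-\log|z|$ is subharmonic and nonpositive on $\{|z|>1\}\cup\{\infty\}$, with value $0$ at $\infty$. By the maximum principle it vanishes identically there, so $\psi(2)>-\infty$.

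\section{Polar sets of qpsh functions}\label{S:qpsh}

Let $V$ be a compact complex manifold and let $\omega$ be a Hermitian form on $V$, that is, a smooth positive $(1,1)$-form which need not be closed. A function is qpsh if it is locally the sum of a psh function and a smooth one. We write $PSH(V,\omega)$ for the set of $\omega$-psh functions, i.e. of integrable qpsh functions $\varphi$ with $\omega+dd^c\varphi\geq0$. Being $\omega$-psh is a local condition, and it is preserved by finite maxima. The polar set of an $\omega$-psh function is clearly locally complete pluripolar, and Theorem B is the converse.

\medskip

\noindent{\em Proof of Theorem B.} If no function $g$ is given, take $g\equiv-\infty$. Since $V$ is compact, we have $g\leq-a$ for some $a>0$, and the cover used in section \ref{S:pfTA} can be taken finite. The sets $\{g\geq-j\}$ are compact and disjoint from $E$, so there is an admissible sequence with $A_j\supset\{g\geq-j\}$. Let $v$ be the corresponding function of Lemma \ref{L:patch}. If $g(z)>-\infty$, then $z\in A_j$ for $j=\lceil-g(z)\rceil$, whence $v(z)\geq-j\geq g(z)-1$. Thus $g-1\leq v\leq2$ on $V$.

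Choose $\varepsilon>0$ such that $\varepsilon(1+3/a)\leq1$ and $\omega+\varepsilon\,dd^c\theta_i\geq0$ for all $i$. The function $\varphi=\varepsilon(v-2)$ has polar set $E$. It is locally a maximum of finitely many of the $\omega$-psh functions $\varepsilon(v_i+\theta_i-2)$, so $\varphi\in PSH(V,\omega)$. Moreover
$$0\geq\varphi\geq\varepsilon(g-3)\geq\varepsilon(1+3/a)\,g\geq g,$$
as required. \qed

\medskip

In particular, let $L$ be an ample line bundle on $V$ and let $\omega$ be the curvature form of a smooth positive metric on $L$. Then the locally complete pluripolar subsets of $V$ are exactly the polar sets of the (singular) positive metrics of $L$.

\section{Pluripolar hulls}\label{S:hull}

A complete pluripolar set is a $G_\delta$ and coincides with its pluripolar hull. We now examine what must be added to these two necessary conditions.

\subsection{Proof of Corollary C}
Fix a continuous psh exhaustion function $u\geq0$ on $X$. Clearly (i) implies (ii).

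Assume that $E=\bigcup_{k\geq1}E_k$, with each $E_k$ locally complete pluripolar, and let $K\subset X\setminus E$ be compact. Let $g=u-1$ on $K$ and $g=-\infty$ elsewhere. Theorem A gives psh functions $\psi_k$ with polar set $E_k$ such that $g\leq\psi_k<2u$. The function $\sum_{k\geq1}2^{-k}\psi_k$ is psh, since it is the decreasing limit of
$$2^{1-m}u+\sum_{k=1}^m2^{-k}\psi_k\qquad\text{as }m\to\infty.$$
It equals $-\infty$ on $E$ and lies between $u-1$ and $2u$ on $K$. So (ii) implies (iii).

Assume (iii). As $E$ is a $G_\delta$, its complement is the union of an increasing sequence of compact sets $A_j$. Let $w_j$ be psh on $X$, equal to $-\infty$ on $E$ and bounded on $A_j$. After subtracting a constant and rescaling, $w_j\leq0$ on $\{u\leq j\}$ and $w_j\geq-2^{-j}$ on $A_j$. Then $\sum w_j$ is psh on $X$ and its polar set is $E$. \qed

\subsection{Proof of Theorem D}
Our set will be the graph of a real function over a polar Cantor set. By a Cantor set we mean a space homeomorphic to $\{0,1\}^{\mathbb N}$. We need the following diagonal construction. It is of the type used by Davies \cite{Da71} to produce a compact family of measures which is not uniformly tight.

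\begin{Lemma}\label{L:diag}
Let $Q$ be a Cantor set and let $J\subset\mathbb R$ be a compact interval. There is a function $f:Q\to J$ whose graph is a $G_\delta$ in $Q\times J$ and meets every compact set $L\subset Q\times J$ which projects onto $Q$.
\end{Lemma}

\begin{proof}
With the Hausdorff distance, the nonempty compact subsets of $Q\times J$ form a compact metric space. Those which project onto $Q$ form a nonempty closed subspace $\mathcal K$. Every nonempty compact metric space is a continuous image of a Cantor set, so there is a continuous surjection $x\mapsto L_x$ from $Q$ onto $\mathcal K$. The set
$$Z=\{(x,t)\in Q\times J:\,(x,t)\in L_x\}$$
is closed and projects onto $Q$. Hence $f(x)=\min\{t:\,(x,t)\in Z\}$ is well defined and lower semicontinuous. Each $L\in\mathcal K$ equals $L_x$ for some $x$, and then it contains $(x,f(x))$. The complement of the graph of $f$ is the union of the open set $\{t<f(x)\}$ and the closed sets $\{t\geq f(x)+1/m\}$, $m\geq1$. So it is an $F_\sigma$.
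\end{proof}

Fix a polar Cantor set $P\subset\C$. There are pairwise disjoint Cantor sets $P_k\subset P$, $k\geq1$, such that every nonempty relatively open subset of $P$ contains one of them. Indeed, identify $P$ with a product of two Cantor sets and enumerate the nonempty clopen rectangles $S_k\times T_k$. Choose distinct points $t_k\in T_k$ and let $P_k=S_k\times\{t_k\}$.

Let $J_k=[1,1+1/k]$, and let $f_k:P_k\to J_k$ be given by Lemma \ref{L:diag}. Define $f:P\to[1,2]$ by $f=f_k$ on $P_k$ and $f=1$ on $P\setminus\bigcup P_k$. We write $(z,w)$ for the coordinates of $\C^2$ and set
$$E=\{(x,f(x)):\,x\in P\}\subset\C^2.$$
This set is bounded, and it is pluripolar because it lies in $P\times\C$. Theorem D is a consequence of the next statement.

\begin{Proposition}\label{P:graph}
The set $E$ is a $G_\delta$ and $E^*=E$. However, every psh function on $\C^2$ which equals $-\infty$ on $E$ is identically $-\infty$ on a line $\{x\}\times\C$, for some $x\in P$.
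\end{Proposition}

\begin{proof}
By Lemma \ref{L:diag}, each set $(P_k\times[1,2])\setminus E$ is an $F_\sigma$. The sets
$$\big(P\setminus(P_1\cup\dots\cup P_m)\big)\times(1+1/m,2],\qquad m\geq1,$$
are relatively open in $P\times[1,2]$ and disjoint from $E$. Together, these two families cover $(P\times[1,2])\setminus E$. Hence $E$ is a $G_\delta$ in the compact set $P\times[1,2]$, and so in $\C^2$.

Let $(a,b)\notin E$. Since $P\setminus\{a\}$ is a polar $G_\delta$, by Deny's theorem it is the $-\infty$ locus of a subharmonic function $p$ on $\C$. Consider the psh function $p(z)$ if $a\notin P$, and $p(z)+\log|w-f(a)|$ if $a\in P$. It equals $-\infty$ on $E$ and is finite at $(a,b)$. Thus $E^*=E$.

Now let $v$ be psh on $\C^2$ with $v=-\infty$ on $E$. We may assume that $v\leq0$ on $P\times\{|w|\leq3\}$. The function
$$M(x)=\max_{|w|\leq2}v(x,w),\qquad x\in P,$$
is usc. If $M(x)=-\infty$ for some $x$, then $v(x,\cdot)\equiv-\infty$ and we are done. Suppose instead that $M$ is finite on $P$. By Baire's theorem one of the closed sets $\{M\geq-A\}$, $A\in\mathbb N$, has nonempty interior in $P$. Hence it contains some $P_k$.

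Let $h$ be the continuous function on $\{|w|\leq3\}$ which equals $1$ on the segment $J_k$, vanishes on $\{|w|=3\}$ and is harmonic elsewhere. Then $\kappa=\min_{|w|\leq2}h>0$. For $x\in P_k$ let $\mu(x)=\max_{J_k}v(x,\cdot)\leq0$. This number is finite, since $v(x,\cdot)\not\equiv-\infty$ and $J_k$ is not polar. The maximum principle gives $v(x,\cdot)\leq\mu(x)h$ on $\{|w|\leq3\}$, so
$$-A\leq M(x)\leq\kappa\,\mu(x),\qquad x\in P_k.$$
It follows that the compact set
$$L=\{(x,t)\in P_k\times J_k:\,v(x,t)\geq-A/\kappa\}$$
projects onto $P_k$. By the choice of $f_k$ it meets $E$, which is impossible since $v=-\infty$ on $E$.
\end{proof}

\subsection{Further examples}
In contrast with Theorem A, the property $E^*=E$ is not local, even for $G_\delta$ sets.

\begin{Example}
Let $E$ be as in Proposition \ref{P:graph}, let $\pi(z,w)=(zw,w)$, and put $E'=\pi(E)$. Since $\pi$ is an automorphism of $\Omega_1=\{w\neq0\}$, the set $E'$ is a $G_\delta$ and equals its pluripolar hull in $\Omega_1$. It does not meet $\Omega_2=\{|w|<1\}$, and $\Omega_1\cup\Omega_2=\C^2$. Nevertheless the origin belongs to the pluripolar hull of $E'$ in $\C^2$. Indeed, if $v$ is psh on $\C^2$ and equals $-\infty$ on $E'$, then $v\circ\pi$ is identically $-\infty$ on some line $\{x\}\times\C$, and $\pi(x,0)=(0,0)$.
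\end{Example}

For closed sets, bounded differences are usually obtained by composing suitable local defining functions with convex functions of one variable. The last example shows why Proposition \ref{P:diff} needs a different construction.

\begin{Example}
Let $(a_n,b_n)=(2^{-n},4^{-n})$ for $n$ even and $(a_n,b_n)=(4^{-n},2^{-n})$ for $n$ odd. The subharmonic functions
$$\phi_1(z)=\sum_{n\geq1}a_n\log|z-1/n|,\qquad\phi_2(z)=\sum_{n\geq1}b_n\log|z-1/n|$$
both have polar set $\{1/n:\,n\geq1\}\subset\C$. Let $z_n=1/n+i\exp(-4^n)$, so that $z_n\to0$. For $m\neq n$ we have $1/(m^2+m)\leq|z_n-1/m|\leq2$. Hence
$$\phi_1(z_n)=-4^na_n+O(1),\qquad\phi_2(z_n)=-4^nb_n+O(1).$$
Along even $n$, $\phi_1(z_n)\to-\infty$ while $\phi_2(z_n)$ stays bounded. Along odd $n$ the roles are reversed. So there are no increasing functions $\chi_1,\chi_2:\mathbb R\to\mathbb R$, tending to $-\infty$ at $-\infty$, for which $\chi_1(\phi_1)-\chi_2(\phi_2)$ is bounded near $0$ off the polar set.
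\end{Example}

\end{document}
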